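\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ord}{\operatorname{ord}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
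\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Manin's conjecture for the moduli space \\ of stable pointed rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We count the rational points of~$M_{0,n}$ whose height in the log canonical
  embedding of~$\Mb_{0,n}$ is at most~$B$. For every $n \ge 5$, their number is
  asymptotic to $c B^{2/(n-3)} (\log B)^{n-1}$, where $c$ is the constant
  predicted by Peyre and by Batyrev and Tschinkel. This proves Manin's conjecture
  over~$\Q$ for this polarization. It was known for $n = 5$, where the moduli
  space is the quintic del Pezzo surface. The proof combines reduction theory for
  points on the projective line with an induction that controls the
  configurations in which three or more points collide.
\end{abstract}

\maketitle

\section{Introduction}

Let $x_1, \ldots, x_n$ be distinct points of~$\PP^1(\Q)$, where $n \ge 4$.
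Choose coordinate vectors $u_1, \ldots, u_n \in \Q^2$ and write
$[ik] = \det(u_i, u_k)$. For a permutation~$\sigma$ of $[n] = \{1, \ldots, n\}$, set
\[ P_\sigma = [\sigma(1)\sigma(2)]\,[\sigma(2)\sigma(3)] \cdots [\sigma(n)\sigma(1)] \,. \]
The projective point $(1/P_\sigma)_\sigma$ depends only on the class
$x \in M_{0,n}(\Q)$ of the configuration modulo~$\PGL(2,\Q)$. We call
\[ H(x) = \prod_v \max_\sigma |P_\sigma|_v^{-1} \]
the \emph{height} of~$x$; here $v$ runs through the places of~$\Q$.
This choice is natural. Let $K$ be the canonical class and $\Delta$ the boundary
of the moduli space~$\Mb_{0,n}$ of stable $n$-pointed rational curves.
Then $\kappa = K + \Delta$ is very ample~\cite{KT}, and the functions~$1/P_\sigma$
define the corresponding \emph{log canonical embedding}~\cite{HP}.

We want to know how many~$x$ have $H(x) \le B$. Manin's conjecture predicts the
answer, but the variety is far from those for which the conjecture is usually
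studied. When $n \ge 7$, its anticanonical class is not big, its Cox ring is not
finitely generated, and its automorphism group is finite.

The arithmetic difficulty can be described in elementary terms. Take the $u_i$
integral and primitive. For a typical configuration, $H(x)$ is close to
$\prod_i \|u_i\|^{n-3}$. However, if $j \ge 3$ of the points are congruent
modulo~$m$, then the height drops by a factor~$m^{(j-1)(j-2)/2}$.
A configuration of small height can therefore have large coordinates in every
coordinate system, and it can satisfy congruences whose moduli are too large for
lattice points to be equidistributed. Most of our work goes into showing that
such configurations are rare.

\subsection*{Main Results}

Let $n \ge 5$.
\begin{enumerate}\addtolength{\itemsep}{1mm}
  \item We prove that there is an explicit constant $c > 0$ such that
        \[ \#\{x \in M_{0,n}(\Q) : H(x) \le B\} \sim c\, B^{2/(n-3)} (\log B)^{n-1} \]
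        (Theorem~\ref{T:main}). Only the boundary has to be removed from~$\Mb_{0,n}$.
  \item The theorem allows any adelic metric on~$\kappa$. It also covers a larger
        family of line bundles, which includes $K + s\Delta$ for all rational~$s$
        with $2/(n-1) < s \le 1$.
  \item We show that the leading constant is the predicted one
        (Proposition~\ref{P:const}), so Manin's conjecture holds in all these cases.
  \item The main step is a bound with a power saving for the proportion of
        configurations with many triple collisions (Proposition~\ref{P:sharp}).
\end{enumerate}

\subsection*{Structure of the paper}

Section~\ref{S:manin} states the conjecture and discusses earlier work.
In Section~\ref{S:red} we express the height in terms of the clusters that the
points form at each place, and we bring every configuration into a balanced
position. Section~\ref{S:bounds} gives upper bounds that are sharp up to a
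factor~$B^\eps$, by forgetting one suitably chosen point at a time.
This factor is removed in Section~\ref{S:sharp}. We deduce the asymptotic formula
in Section~\ref{S:main} and identify its constant in Section~\ref{S:const}.

Implied constants may depend on the number of points, on the metric and on
$\eps > 0$, which is arbitrarily small. The letters $\delta$ and~$C$ denote
positive constants that depend only on the number of points and may change from
line to line.

\section{Manin's conjecture and the moduli space} \label{S:manin}

Let $V$ be a smooth projective rational variety over~$\Q$, and let $L$ be a big
$\Q$-line bundle on~$V$ with an adelic metric and associated height~$H_L$.
Let $a$ be the least real number for which $K_V + aL$ is pseudoeffective.
We assume that this class is represented by an effective divisor of Iitaka
dimension zero, with complement~$V^\circ$, and that the geometric Picard group
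of~$V^\circ$ is free of rank~$b$ with trivial Galois action.
\emph{Manin's conjecture}~\cite{FMT,BM}, with the constant of Peyre~\cite{Pey}
and Batyrev--Tschinkel~\cite{BT}, says that outside an exceptional set the number
of rational points with $H_L \le B$ is asymptotic to
\begin{equation} \label{E:manin}
  a^{b-1} \alpha \tau \, B^a (\log B)^{b-1} \,.
\end{equation}
The volume~$\alpha$ and the Tamagawa number~$\tau$ are recalled in
Section~\ref{S:const}. Beyond Fano varieties this prediction cannot be taken for
granted: Lehmann and Tanimoto~\cite{LT} have constructed a rational threefold for
which it fails after the removal of any thin set.

The space $\Mb_{0,5}$ is the split del Pezzo surface of degree~$5$, and there
$\kappa = -K$. The conjecture for this surface is a theorem of
de~la~Bret\`eche~\cite{B5}. Browning~\cite{Bro} gave a proof using a conic
bundle structure, Bernert and Derenthal~\cite{BD} extended the result to number
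fields, and Bernert, Derenthal and Wilsch~\cite{BDW} treated arbitrary metrics.
De~la~Bret\`eche~\cite{B6} also proved the conjecture for the Segre cubic.
This amounts to counting on~$\Mb_{0,6}$ with respect to~$-K$, which is not ample
and is not among the line bundles considered here. For $n \ge 6$ we know of no
earlier asymptotic formula for an ample height.

The proofs just cited use either the universal torsor or the special geometry of
a surface. For $n \ge 7$, the space~$\Mb_{0,n}$ is not a Mori dream space, by work
that began with Castravet and Tevelev~\cite{CT} and was completed by
Mullane~\cite{Mul} and Braun~\cite{Bra}. Its anticanonical class is not
big~\cite{KM}, and since its automorphism group is the symmetric
group~\cite{BMe}, it is not an equivariant compactification of a homogeneous space.

From now on, $n \ge 5$ and $a = 2/(n-3)$. The components $D_S = D_{[n] \setminus S}$
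of~$\Delta$ correspond to the subsets $S \subset [n]$ with $2 \le |S| \le n-2$.
Throughout the paper, \emph{we write $j = |S|$ in sums and products over~$S$.}
The coefficient of~$D_S$ in the standard expression for~$K$ is
$j(n-j)/(n-1) - 2$; see~\cite{KM}. Summing over the components of~$\Delta$, we get
\[ \kappa = \sum \frac{(j-1)(n-1-j)}{n-1} D_S \qquad\text{and}\qquad
   K + a\kappa = E := \sum \frac{(j-2)(n-2-j)}{n-3} D_S \,. \]
Let $M^\circ$ be the complement of the support of~$E$. It is the quotient by the
free action of~$\PGL(2)$ of the set $U \subset (\PP^1)^n$ of tuples in which no
three points coincide. The complement of~$U$ has codimension~$2$. Hence $M^\circ$
has only constant regular functions, and
\begin{equation} \label{E:Pic}
  \Pic M^\circ = \{(d_1, \ldots, d_n) \in \Z^n : d_1 + \ldots + d_n \text{ is even}\} \,.
\end{equation}

\begin{definition}
  A $\Q$-line bundle on~$\Mb_{0,n}$ is \emph{admissible} if it has the form
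  $L = \kappa + F$, where $F$ is an effective $\Q$-divisor (possibly zero)
  that does not meet~$M^\circ$.
\end{definition}

For example, $K + s\Delta = \frac{s(n-1)-2}{n-3} \kappa + (1-s) E$ is a positive
multiple of an admissible bundle when $2/(n-1) < s \le 1$.
If $L$ is admissible, then $K + aL = E + aF$ is effective of Iitaka dimension zero.
It has degree zero on a general fiber of a forgetful map
$\Mb_{0,n} \to \Mb_{0,n-1}$, on which $L$ has positive degree.
So the invariants in~\eqref{E:manin} are $a = 2/(n-3)$, $V^\circ = M^\circ$ and $b = n$.

An adelic metric on~$L$ and the metric on~$\kappa$ that defines~$H$ induce a metric
on~$\mathcal{O}(F)$. Let $f_v$ be the reciprocal of the $v$-adic norm of its
canonical section. Then
\begin{equation} \label{E:HL}
  H_L(x) = H(x) \prod_v f_v(x) \qquad\text{for $x \in M_{0,n}(\Q)$.}
\end{equation}
Each $f_v$ is continuous on~$M_{0,n}(\Q_v)$ and bounded below by a positive constant.
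For almost all primes~$p$ we have $f_p \ge 1$, with equality on tuples of which no
three points are congruent modulo~$p$. In particular, $H_L \gg H$.

\section{Reduction of point configurations} \label{S:red}

Because we will argue by induction, we let the number~$N$ of points vary.
We use the Euclidean norm on~$\R^2$ and the maximum norm on~$\Q_p^2$.
The chordal distance on~$\PP^1(\Q_v)$ is
$d_v(u, u') = |\det(u,u')|_v / (\|u\|_v \|u'\|_v) \le 1$.

Let $\theta = (\theta_1, \ldots, \theta_N)$ be a tuple of distinct points
of~$\PP^1(\Q_v)$; we abbreviate $d_v(\theta_i, \theta_k)$ to~$d_v(i,k)$.
For $S \subset [N]$ with $|S| \ge 2$, let $\diam S$ be the largest distance
within~$S$ and $\sep S$ the distance from~$S$ to its complement, with $\sep [N] = 1$.
We measure how tightly $S$ is clustered by
\[ m_{S,v} = \max\{1, \sep S/\diam S\} \,. \]
For $N \ge 4$ we also set
\[ \lambda_v = \prod_{i<k} d_v(i,k) \Big/
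               \min_\sigma \prod_{i \in \Z/N\Z} d_v\bigl(\sigma(i), \sigma(i+1)\bigr) \]
and
\[ \gamma_N(j) = \frac{(j-1)(j-2)}{N-3} \quad\text{for $1 \le j < N$,} \qquad \gamma_N(N) = N \,. \]

\begin{lemma} \label{L:cluster}
  Any two sets~$S$ with $m_{S,v} > 1$ are disjoint or nested. Moreover, the
  following relations hold, with equality when $v$ is finite.
  \begin{enumerate}[\upshape(a)]
    \item $d_v(i,k) \asymp \prod_{S \ni i,k} m_{S,v}^{-1}$.
    \item For $T \subset A \subset [N]$ with $|T| \ge 2$, the number~$m_{T,v}$ of the
          subtuple $(\theta_i)_{i \in A}$ is $\asymp \prod_{S \cap A = T} m_{S,v}$.
    \item $\lambda_v^{2/(N-3)} \asymp \prod_S m_{S,v}^{-\gamma_N(j)}$ if $N \ge 4$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  If $S$ and~$S'$ meet and are not nested, then $\sep S \le \diam S'$ and
  $\sep S' \le \diam S$, so $m_{S,v}$ and~$m_{S',v}$ cannot both exceed~$1$.

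  Suppose that the distance is an ultrametric. Then the proper subsets with
  $m_{S,v} > 1$ are balls. Along the chain of balls containing a given point, the
  separation of each ball is the diameter of the next. So the products in (a)
  and~(b) telescope, and we obtain equalities. For $v = \infty$, let $d^*(i,k)$ be
  the minimum, over all chains from~$i$ to~$k$ in~$[N]$, of the longest step.
  This is an ultrametric with $d^* \le d_\infty \le N d^*$, and passing to it changes
  all our quantities by bounded factors.

  Finally, $\lambda_v$ is the maximum, over cyclic orderings of~$[N]$, of the product
  of~$d_v(i,k)$ over the non-adjacent pairs. A proper subset of size~$j$ contains
  at least $\binom{j-1}{2}$ such pairs, with equality for an interval, and $[N]$
  contains $N(N-3)/2$ of them. There is an ordering in which all sets with
  $m_{S,v} > 1$ are intervals. So (c) follows from~(a).
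\end{proof}

\begin{definition}
  A \emph{framed configuration} $(\Lambda; \pm u_1, \ldots, \pm u_N)$ consists of a
  lattice $\Lambda \subset \R^2$ of covolume~$1$ and pairwise non-proportional
  primitive vectors $u_i \in \Lambda$, taken up to sign. We put $X_i = \|u_i\|^2$.
\end{definition}

The directions of the~$u_i$ in~$\R^2$ give a tuple~$\theta_\infty$.
Their coordinates in a basis of~$\Lambda$ give tuples~$\theta_p$ and, if $N \ge 3$,
a point $x \in M_{0,N}(\Q)$; we say that the framed configuration lies \emph{over}~$x$.
The numbers $m_{S,v}$ and~$\lambda_v$ do not depend on the basis. We write
\[ m_S^f = \prod_p m_{S,p} \in \Z_{\ge 1} \qquad\text{and}\qquad m_S = m_S^f\, m_{S,\infty} \,. \]
For $N \ge 4$ it is convenient to replace the height by $\Phi(x) = H(x)^{2/(N-3)}$.

The determinants $[ik]$ are nonzero integers, so $X_i X_k \ge 1$ for $i \ne k$.
The product formula gives $\sqrt{X_i X_k} \prod_v d_v(i,k) = 1$, whence
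\begin{equation} \label{E:pairs}
  \sqrt{X_i X_k} \asymp \prod_{S \ni i,k} m_S \qquad\text{and}\qquad
  \prod_i X_i \asymp \prod_S m_S^{j(j-1)/(N-1)} \,.
\end{equation}
For $N \ge 4$, we multiply all $1/P_\sigma$ by $\prod_{i<k} [ik]$, which does not
change the height, and obtain
\begin{equation} \label{E:Phi}
  \Phi(x) = \prod_i X_i \prod_v \lambda_v^{2/(N-3)}
          \asymp \prod_i X_i \prod_S m_S^{-\gamma_N(j)} \,.
\end{equation}
Combining \eqref{E:pairs} and~\eqref{E:Phi}, we see that
\begin{equation} \label{E:Hm}
  H(x)^{N-1} \asymp \prod_{2 \le j \le N-2} m_S^{e_j} \,, \qquad\text{where } e_j = (j-1)(N-1-j) \,.
\end{equation}

Now let $N \ge 5$, and let $x^{(k)}$ be obtained from~$x$ by forgetting the $k$th point.
We apply~\eqref{E:Hm} to each~$x^{(k)}$ and use Lemma~\ref{L:cluster}(b). Since
\[ j(j-2)(N-1-j) + (N-j)(j-1)(N-2-j) = (N-2)(e_j - 1) \,, \]
the result is
\begin{equation} \label{E:forget}
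  \prod_k H(x^{(k)}) \asymp \prod_{2 \le j \le N-2} m_S^{e_j - 1} \,.
\end{equation}
We measure the triple collisions in~$x$ by
\begin{equation} \label{E:G}
  G(x) := H(x)^{-(N-1)(N-4)} \prod_k H(x^{(k)})^{N-3}
       \asymp \prod_{3 \le j \le N-3} m_S^{(j-2)(N-2-j)} \,.
\end{equation}
This depends only on~$x$, and the estimate holds for every framed configuration
over~$x$. We have $1 \ll G(x) \ll \Phi(x)^C$.

Next we select good frames. Let $\HH$ be the upper half-plane, with boundary
$\PP^1(\R)$ and base point $z_0 = \sqrt{-1}$; the group $\PGL(2,\R)$ acts on it as the
full isometry group. We use the following result of Stoll and
Cremona~\cite[Prop.~5.1 and Cor.~5.4]{SC}. For a tuple~$\theta$ of $N \ge 3$ distinct
points of~$\PP^1(\R)$, there is a unique point $z(\theta) \in \HH$ at which the unit
tangent vectors pointing to the~$\theta_i$ sum to zero. The map~$z$ is therefore
equivariant. It is also continuous, since $z(\theta)$ is the minimizer of a proper,
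strictly convex function that varies continuously with~$\theta$.
Let $r_0$ be the radius of a hyperbolic disk of area~$\pi/6$.

\begin{definition}
  Let $N \ge 4$. A tuple of distinct points of~$\PP^1(\R)$ is \emph{balanced} if
  $\dist(z(\theta), z_0) \le r_0$. A tuple of distinct points of~$\PP^1(\Q_p)$ is
  \emph{balanced} if each residue class modulo~$p$ contains at most $N/2$ of the
  points and the class of~$\theta_1$ contains fewer than~$N/2$.
  A framed configuration is \emph{balanced} if all~$\theta_v$ are.
\end{definition}

The space of lattices of covolume~$1$ is $\PGL(2,\R)/\PGL(2,\Z)$. We normalize Haar
measure so that it has volume~$1$. For a set of framed configurations, let $\mu$ be
the integral over~$\Lambda$ of the number of its members with lattice~$\Lambda$.

Fix a tuple $(x_1, \ldots, x_N)$ representing $x \in M_{0,N}(\Q)$, where $N \ge 3$.
The framed configurations over~$x$ correspond bijectively to the pairs $(\Lambda_0, g)$,
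where $\Lambda_0$ is a homothety class of lattices in~$\Q^2$ and $g \in \PGL(2,\R)$.
Here $\Lambda$ is $g\Lambda_0$, rescaled, and $u_i$ lies on the line~$g x_i$.
In these terms, $\mu$ is counting measure times Haar measure. A fundamental domain
for~$\PGL(2,\Z)$ in~$\HH$ has area~$\pi/6$, so for $\Omega \subset \HH$,
\begin{equation} \label{E:area}
  \text{the set $\{g : g^{-1} z_0 \in \Omega\}$ has measure $\tfrac{6}{\pi} \operatorname{area}(\Omega)$.}
\end{equation}

Recall that the homothety classes of lattices in~$\Q_p^2$ are the vertices of the
Bruhat--Tits tree, whose ends are the points of~$\PP^1(\Q_p)$. A class~$\Lambda_0$ is
the same as a choice of one vertex for each~$p$, almost all of them standard.
The exponent $\log_p m_{S,p}$ is the number of edges beyond which, as seen from the
chosen vertex, lie exactly the points~$x_i$ with $i \in S$.

In the next proof, the argument on the tree is the one that Hutz and
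Stoll~\cite[\S7]{HS}, following Rumely~\cite{Rum}, use for the uniqueness of minimal
models of rational maps of even degree. Averaging over a ball in order to count orbits
is a technique of Bhargava; see~\cite{BY} for binary forms ordered by the Julia invariant.

\begin{proposition} \label{P:balanced}
  Let $N \ge 4$ and $x \in M_{0,N}(\Q)$. The balanced framed configurations over~$x$
  have $\mu$-measure~$1$. They satisfy $m_S \ll 1$ whenever $|S| > N/2$, and all of
  $m_S$, $X_i$, $X_i^{-1}$, $|[ik]|$ and $d_\infty(i,k)^{-1}$ are $\ll \Phi(x)^C$.
\end{proposition}

\begin{proof}
  Fix~$p$. Give $x_1$ weight~$3/2$ and the other points weight~$1$. The two sides of
  an edge never have the same weight, because the total weight is not an integer.
  Orient each edge toward its heavier side. Then the tuple is balanced at a vertex
  exactly when this vertex has no outgoing edge. No vertex has two outgoing edges,
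  so there is at most one such vertex. One exists, because there is no infinite
  oriented path: far along a ray, at most one of the points lies ahead.
  For almost all~$p$ it is the standard vertex. So exactly one class~$\Lambda_0$ is
  balanced at all primes. The condition on~$g$ is
  $\dist(z(x_1, \ldots, x_N), g^{-1} z_0) \le r_0$, and~\eqref{E:area} gives the first claim.

  Let $|S| > N/2$. Clearly $m_{S,p} = 1$. If $N$ unit vectors sum to zero, then more
  than $N/2$ of them cannot all be very close to each other. So $\diam S \gg 1$ when
  $z(\theta_\infty) = z_0$. The same holds when $\dist(z(\theta_\infty), z_0) \le r_0$,
  since elements of a compact subset of~$\PGL(2,\R)$ distort $d_\infty$ by bounded
  factors. Thus $m_S \ll 1$. The other~$m_S$ are bounded by~\eqref{E:Hm}, and the
  remaining bounds follow from \eqref{E:pairs} and Lemma~\ref{L:cluster}(a).
\end{proof}

\section{Bounds for the number of configurations} \label{S:bounds}

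We begin with a standard estimate for primitive vectors; compare~\cite[Lemma~2]{HB}.

\begin{lemma} \label{L:one}
  Let $\Lambda$ be a lattice of covolume~$1$. For each place~$v$, let a direction~$y_v$
  and a radius $\rho_v > 0$ be given, where $\rho_p \in \{1, p^{-1}, p^{-2}, \ldots\}$ and
  almost all $\rho_p$ are~$1$. The number of primitive $u \in \Lambda$ with $\|u\|^2 \le X$
  and $d_v(u, y_v) \le \rho_v$ for all~$v$ is $\ll 1 + X \prod_v \rho_v$.
\end{lemma}

\begin{proof}
  These vectors lie in a sublattice of covolume $\prod_p \rho_p^{-1}$ and in a rectangle
  of area~$4X\rho_\infty$ centered at the origin. If two of them are independent, then
  the number of points of the sublattice in the rectangle is bounded by a constant
  times area over covolume. Otherwise there are at most two of them.
\end{proof}

Let $\nu_v$ be the probability measure on~$\PP^1(\Q_v)$ that is invariant under the
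isometries of the norm. We use the same symbol for its powers.
Siegel's mean value theorem for primitive vectors~\cite{Sie} says that
\begin{equation} \label{E:Siegel}
  \mu\{(\Lambda; \pm u) : X < \|u\|^2 \le X',\ \text{$u$ has direction in~$I$}\}
    = \frac{3}{\pi} (X' - X)\, \nu_\infty(I) \,.
\end{equation}

\begin{corollary} \label{C:box}
  The framed configurations with $X_i \asymp \sX_i$ for all~$i$ have measure
  $\ll \prod_i \sX_i$. Those among them in which three points are congruent modulo a
  given prime~$p$ have measure $\ll p^{-2} \prod_i \sX_i$.
\end{corollary}

\begin{proof}
  Assume that the set is nonempty and that $\sX_1 \le \ldots \le \sX_N$.
  Then $\sX_k \gg 1$ for $k \ge 2$. We use~\eqref{E:Siegel} for $(\Lambda; \pm u_1)$ and
  Lemma~\ref{L:one} for the other vectors. If the points with indices $i < k < l$ are
  congruent modulo~$p$, then $p \le |[ik]| \ll \sX_k \le \sX_l$. So the lemma saves a
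  factor~$p$ for each of $u_k$ and~$u_l$.
\end{proof}

The term~$1$ in Lemma~\ref{L:one} will dominate on most fibers of a fixed forgetful map.
The following lemma lets us avoid these fibers by choosing which point to forget.

\begin{lemma} \label{L:drop}
  For $N \ge 5$ there is $\eta > 0$ such that $\min_k \Phi(x^{(k)}) \ll \Phi(x)^{1-\eta}$
  for all $x \in M_{0,N}(\Q)$.
\end{lemma}

\begin{proof}
  By \eqref{E:forget} and~\eqref{E:Hm}, the exponents of~$m_S$ in
  $\prod_k \Phi(x^{(k)})$ and in~$\Phi(x)^N$ are
  \[ \frac{2(e_j - 1)}{N-4} \qquad\text{and}\qquad \frac{2N e_j}{(N-1)(N-3)} \,, \]
  respectively. The first is smaller than the second if and only if
  $3 e_j < (N-2)^2 - 1$. This is true because $e_j \le (N-2)^2/4$ and $N \ge 5$.
\end{proof}

\begin{lemma} \label{L:fiber}
  Let $N \ge 5$, $x' \in M_{0,N-1}(\Q)$ and $B, Y > 0$. The number of $x \in M_{0,N}(\Q)$
  with $x^{(N)} = x'$, $\Phi(x) \le B$ and $G(x) \ge Y$ is
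  \[ \ll \Phi(x')^\eps \Bigl(1 + \frac{B}{\Phi(x')\, Y^\delta}\Bigr) \,. \]
\end{lemma}

\begin{proof}
  Fix a balanced framed configuration over~$x'$. Each~$x$ is obtained by adding a
  primitive vector~$u_N$ of its lattice. In the resulting framed configuration,
  $m_S \ll 1$ for $|S| \ge N-1$, by Proposition~\ref{P:balanced} and
  Lemma~\ref{L:cluster}(b).

  At each place~$v$, let $i_v < N$ be the index of a point nearest to the $N$th point,
  and let $\rho_v$ be the distance from the $N$th point to the second nearest one
  (ties are allowed). Lemma~\ref{L:cluster}(a) shows that
  \[ \rho := \prod_v \rho_v \asymp \prod_{S \ni N,\ j \ge 3} m_S^{-1} \,. \]
  We compare~\eqref{E:Phi} for $x$ and for~$x'$. In the quotient
  $\Phi(x)/(\Phi(x') X_N \rho)$, the sets of size~$2$ contribute nothing. For
  $3 \le j \le N-2$, the exponent of~$m_S$ is
  \begin{align*}
    \gamma_{N-1}(j) - \gamma_N(j) &= \frac{(j-1)(j-2)}{(N-3)(N-4)} && \text{if $N \notin S$,} \\
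    \gamma_{N-1}(j-1) - \gamma_N(j) + 1 &= \frac{(N-1-j)(N-2-j)}{(N-3)(N-4)} && \text{if $N \in S$.}
  \end{align*}
  These exponents are nonnegative, and they are positive for $j \le N-3$.
  By~\eqref{E:G}, the quotient is $\gg G(x)^\delta$. So the points we are counting satisfy
  \[ X_N \rho \ll T := B\, Y^{-\delta}/\Phi(x') \,. \]

  Let $D = \prod_{i<k<N} |[ik]| \ll \Phi(x')^C$. The ultrametric inequality gives
  $|D|_p \le \rho_p \le 1$, and the triangle inequality gives $\rho_\infty \gg \Phi(x')^{-C}$.
  So the number of possibilities for the pairs $(i_p, \rho_p)$ with $p \mid D$, the
  index~$i_\infty$ and the dyadic range of~$\rho_\infty$ is
  \[ \ll \log\bigl(2\Phi(x')\bigr) \prod_{p \mid D} N (1 + \ord_p D) \ll \Phi(x')^\eps \,. \]
  For each of them, $\|u_N\|^2 \ll T/\rho$, and $u_N$ is within distance~$\rho_v$
  of~$u_{i_v}$ at every place. By Lemma~\ref{L:one} there are $\ll 1 + T$ such vectors.
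\end{proof}

\begin{proposition} \label{P:weak}
  Let $B, Y \ge 1$.
  \begin{enumerate}[\upshape(a)]
    \item For $N \ge 4$, we have $\#\{x \in M_{0,N}(\Q) : \Phi(x) \le B\} \ll B^{1+\eps}$.
    \item For $N \ge 5$, we have
          $\#\{x \in M_{0,N}(\Q) : \Phi(x) \le B,\ G(x) \ge Y\} \ll B^{1+\eps} Y^{-\delta}$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  For $N = 4$, the function~$H$ is comparable to the height of the cross ratio and
  $\Phi = H^2$, so (a) holds. Let $N \ge 5$ and assume (a) for~$N-1$.
  The functions $\Phi$ and~$G$ are symmetric in the points. By Lemma~\ref{L:drop}, it
  therefore suffices to count the~$x$ for which $x' = x^{(N)}$ satisfies
  $\Phi(x') \ll B^{1-\eta}$. Summing Lemma~\ref{L:fiber} over dyadic ranges of~$\Phi(x')$,
  we find that for any $Y > 0$, the number of these with $\Phi(x) \le B$ and $G(x) \ge Y$ is
  \[ \ll B^{1-\eta+\eps} + B^{1+\eps} Y^{-\delta} \,. \]
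  Since $G \gg 1$, this proves~(a). In~(b) we may assume that $Y \ll B^C$, and then the
  second term absorbs the first once $\delta$ is small enough.
\end{proof}

\section{A bound of the correct order} \label{S:sharp}

The factor~$B^\eps$ in Proposition~\ref{P:weak}(b) makes it useless when $Y$ is small.
We will therefore apply that proposition only to the points of a configuration whose
size is bounded by a power of~$G$. The loss is then $G^\eps$, which we can afford.
These points need not be balanced by themselves, so we first bound the measure of
their possible frames.

\begin{lemma} \label{L:frames}
  Let $N \ge 3$, $x \in M_{0,N}(\Q)$ and $Q, M, M' \ge 1$. The framed configurations
  over~$x$ with
  \[ \max_i X_i \ll Q\,, \qquad m_{[N]} \ll M \qquad\text{and}\qquad \prod_{|T| = N-1} m_T \ll M' \]
  have measure $\ll Q^\eps M^2 M'$.
\end{lemma}

\begin{proof}
  All these configurations satisfy $m_T \ll Q$ for every~$T$, and $d_\infty(i,k) \gg 1/Q$.
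  Let $D \ll Q^C$ be the product of the $|[ik]|$ for one of them. Fix the integers
  $m = m_{[N]}^f$ and $m' = \prod_{|T| = N-1} m_T^f$. There are $\ll MM'$ choices,
  so it is enough to show that each contributes $\ll Q^\eps M$.

  We first count the classes~$\Lambda_0$. In the Bruhat--Tits tree at~$p$, the union
  of the geodesics joining the~$x_i$ consists of a finite subtree and $N$ rays.
  The edges of the finite subtree are those with at least two points on each side,
  so it has at most $1 + \ord_p D$ vertices. The vertex given by~$\Lambda_0$ is at
  distance~$\ord_p m$ from the union, and its projection to the union is at
  distance~$\ord_p m'$ from the finite subtree. So there are at most $1 + \ord_p D$
  possible projections if $p \nmid m'$, and at most~$N$ if $p \mid m'$. For each of them
  there are at most $p^{\ord_p m}$ vertices. Altogether there are $\ll Q^\eps m$ classes.

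  Now we consider~$g$ and put $z = g^{-1} z_0$. Then $d_\infty(i,k)^{-1}$ is the
  hyperbolic cosine of the distance from~$z$ to the geodesic joining $x_i$ and~$x_k$.
  Hence $z$ is within $\log Q + O(1)$ of all three sides of the ideal triangle
  $x_1 x_2 x_3$, and so within $\log Q + O(1)$ of its center. Since
  $m_{[N],\infty} \ll M/m$, it is also within $\log(M/m) + O(1)$ of one of the
  $\binom{N}{2}$ geodesics. The tube of radius~$r$ about a geodesic segment of
  length~$\ell$ has area $2\ell \sinh r$. By~\eqref{E:area}, the possible~$g$ have measure
  $\ll (M/m) \log 2Q$.
\end{proof}

For $3 \le r \le N$, we define $\beta_N(r) = \gamma_N(r)$ if $r \le N-2$, and
$\beta_N(r) = r-2$ otherwise.

\begin{corollary} \label{C:small}
  Let $N \ge 1$ and $Q \ge 1$. Let $\sX_i \le Q$ for $i \in [N]$, and let $M_T \ge 1$ for
  $|T| \ge 3$. The framed configurations with $X_i \asymp \sX_i$ and $m_T \asymp M_T$
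  have measure
  \[ \ll Q^\eps \prod_i \sX_i \prod_{|T| \ge 3} M_T^{-\beta_N(|T|)} \,. \]
\end{corollary}

\begin{proof}
  For $N \le 2$ this follows from Corollary~\ref{C:box}. For $N = 3$ there is only
  one~$x$, and by~\eqref{E:pairs} we can apply Lemma~\ref{L:frames} with $M = M_{[3]}$ and
  $M' \asymp \sX_1 \sX_2 \sX_3/M^3$. For $N \ge 4$, Proposition~\ref{P:weak}(a)
  and~\eqref{E:Phi} bound the number of~$x$ by
  $O\bigl(Q^\eps \prod_i \sX_i \prod_T M_T^{-\gamma_N(|T|)}\bigr)$. We multiply this by the
  bound in Lemma~\ref{L:frames}, and note that $\gamma_N(N) - 2 = N-2$ and
  $\gamma_N(N-1) - 1 = N-3$.
\end{proof}

We return to $n$ points. Let $\calS$ be the set of all $S \subset [n]$ with
$3 \le |S| \le n/2$. For $3 \le j \le n/2$ we have
\begin{equation} \label{E:gamma}
  \gamma_n(j) < j - 2 \qquad\text{and}\qquad
  \gamma_n(j) - \gamma_n(j-1) = \frac{2(j-2)}{n-3} \le 1 \,.
\end{equation}

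\begin{proposition} \label{P:sharp}
  For $B \ge 2$ and $Y \ge 1$,
  \[ \#\{x \in M_{0,n}(\Q) : \Phi(x) \le B,\ G(x) \ge Y\} \ll Y^{-\delta} B (\log B)^{n-1} \,. \]
\end{proposition}

\begin{proof}
  By Proposition~\ref{P:balanced}, we have to bound the measure of the corresponding
  balanced framed configurations. We divide them into \emph{boxes} by fixing the dyadic
  ranges of the~$X_i$ and, for $S \in \calS$, of $m_S^f$ and~$m_{S,\infty}$.
  In a box we have $X_i \asymp \sX_i$ and $m_S \asymp M_S$, where $\sX_i$ and $M_S \ge 1$
  are powers of~$2$. Set
  \[ Q = \prod_{S \in \calS} M_S \qquad\text{and}\qquad
     \Psi = \prod_i \sX_i \prod_{S \in \calS} M_S^{-\gamma_n(j)} \,. \]
  Then $\Phi(x) \asymp \Psi$ and $Q \ll G(x) \ll Q^C$ on the box. We claim that
  \begin{equation} \label{E:claim}
    \mu(\text{box}) \ll Q^{-\delta}\, \Psi \,.
  \end{equation}

  Let $A = \{i : \sX_i < Q\}$. If $A = [n]$, then $\Psi \le Q^n$, and
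  Proposition~\ref{P:weak}(b) bounds the measure by
  $O(\Psi^{1+\eps} Q^{-\delta})$. This gives~\eqref{E:claim} in this case.

  Now assume that $N = |A| < n$. If $A$ is empty, we replace it by~$\{1\}$.
  For $S \in \calS$, write $r = |S \cap A|$. We choose the configuration in three steps.

  First we choose $\Lambda$ and the~$u_i$ with $i \in A$. By Lemma~\ref{L:cluster}(b) and
  Corollary~\ref{C:small} (or by~\eqref{E:Siegel}, if $N = 1$), this contributes
  \[ \ll Q^\eps \prod_{i \in A} \sX_i \prod_{S \in \calS,\ r \ge 3} M_S^{-\beta_N(r)} \,. \]

  Next we choose the integers~$m_S^f$ for $S \in \calS$. If $r \le 1$, there are $\ll M_S$
  possibilities. If $r \ge 2$, then $m_S^f$ divides a determinant $[ik]$ with
  $i, k \in A$. This is a nonzero integer of size $\ll Q$, so there are $\ll Q^\eps$
  possibilities.

  Finally we choose the~$u_k$ with $k \notin A$, one after the other. Let $\calS_k$ consist
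  of the $S \in \calS$ that contain~$k$ and the index of a vector chosen earlier.
  For a prime~$p$, the sets $S \in \calS_k$ with $p \mid m_S^f$ form a chain. If there
  are any, pick an earlier index~$i$ in the smallest one. This choice depends only on
  data already fixed, and
  \[ d_p(i,k) \le \prod_{S \in \calS_k} m_{S,p}^{-1} \,. \]
  The same inequality holds at~$\infty$, up to a constant factor, for one of the earlier
  indices~$i$. Since $\sX_k \ge Q$, Lemma~\ref{L:one} shows that there are
  $\ll \sX_k \prod_{S \in \calS_k} M_S^{-1}$ choices for~$u_k$.
  A given~$S$ belongs to~$\calS_k$ for exactly $j - \max\{r,1\}$ values of~$k$.

  Multiplying the three contributions, we obtain
  \[ \mu(\text{box}) \ll Q^\eps \prod_i \sX_i \prod_{S \in \calS} M_S^{-t_S} \,, \]
  where $t_S = j - r + \gamma_N(r)$ if $3 \le r \le N-2$, and $t_S = j-2$ in all other cases.
  In the first case, $N < n$ and~\eqref{E:gamma} give
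  $t_S > j - r + \gamma_n(r) \ge \gamma_n(j)$. In the other cases, $t_S > \gamma_n(j)$
  by~\eqref{E:gamma}. This proves~\eqref{E:claim}.

  It remains to sum over the boxes that occur. They satisfy $\Psi \ll B$, $Q^C \gg Y$ and,
  by Proposition~\ref{P:balanced}, $|\log \sX_i| \ll \log B$. For fixed~$M_S$, the sum
  of~$\Psi$ over~$\sX_n$ is a geometric series, so the sum over all~$\sX_i$ is
  $\ll B (\log B)^{n-1}$. For fixed~$Q$, there are $\ll (\log 2Q)^C$ choices for the other
  dyadic ranges. Summing over the powers $Q \gg Y^{1/C}$ of~$2$ finishes the proof.
\end{proof}

\section{The asymptotic formula} \label{S:main}

Let $Z = \prod_v \PP^1(\Q_v)^n$, with the probability measure $\nu = \prod_v \nu_v$.
A framed configuration defines a point $\theta = (\theta_v) \in Z$, up to the action
of~$\GL(2,\hat\Z)$ on the components at the finite places. We first show that these
points are equidistributed. Set
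\[ W_n = \frac{2}{(n-2)\,(n-2)!} \,. \]
This is the volume of the polytope
$\{t \in \R^n : \sum_i t_i = 1,\ t_i + t_k \ge 0 \text{ for } i \ne k\}$
with respect to $dt_1 \cdots dt_{n-1}$. Indeed, the part where all $t_i \ge 0$ has
volume $1/(n-1)!$. At most one coordinate can be negative. If $t_1 = -s < 0$, then
$t_i = s + s_i$ for $i \ge 2$, with $s_i \ge 0$ and $(n-2)s + \sum_i s_i = 1$. So each of
the $n$ remaining parts has volume $1/((n-2)(n-1)!)$.

\begin{proposition} \label{P:equi}
  Let $w \colon Z \to \R_{\ge 0}$ be bounded, $\GL(2,\hat\Z)$-invariant and continuous
  almost everywhere, and assume that it depends on only finitely many places. Then
  \[ \mu\Bigl\{\prod_i X_i \le B\, w(\theta)\Bigr\}
       = \Bigl(\Bigl(\frac{3}{\pi}\Bigr)^n W_n \int_Z w \,d\nu + o(1)\Bigr) B (\log B)^{n-1} \,. \]
\end{proposition}

\begin{proof}
  The left hand side is monotone in~$w$, and $w$ can be enclosed between invariant step
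  functions with almost the same integral. So it suffices to treat the indicator function
  of a set $Z' \subset Z$ defined by requiring that the $i$th real direction lie in an
  arc~$I_i$, for each~$i$, and that the tuple of residues modulo~$q$ lie in a
  $\GL(2,\Z/q\Z)$-invariant subset of~$\PP^1(\Z/q\Z)^n$. In this proof, implied constants
  may depend on~$Z'$.

  The vector $t = (\log X_i)$ lies in the region~$\mathcal{D}$ defined by $t_i + t_k \ge 0$
  and $\sum_i t_i \le \log B$. On~$\mathcal{D}$ we have $|t_i| \le \log B$. Fix a small
  $\eta > 0$. Applying Corollary~\ref{C:box} to unit cubes, we see that the configurations
  with $t_i + t_k \le 2\eta \log B$ for some $i \ne k$ contribute
  $O(\eta B (\log B)^{n-1})$ when $B$ is large. We cover the rest of~$\mathcal{D}$ by a grid
  of cubes $\sX_i < X_i \le e^\eta \sX_i$; these satisfy $\sX_i \sX_k \ge B^\eta$ for $i \ne k$.
  We claim that the configurations in such a cube with $\theta \in Z'$ have measure
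  \begin{equation} \label{E:cube}
    \bigl(\nu(Z') + o(1)\bigr) \prod_i \frac{3}{\pi} (e^\eta - 1) \sX_i \,,
  \end{equation}
  uniformly in the cube as $B \to \infty$.

  We may assume that $\sX_1$ is the smallest of the~$\sX_i$. Let $s$ be the length of a
  shortest nonzero vector of~$\Lambda$. Suppose first that
  $s^2 < B^{-\eta/4} \min\{1, \sX_1\}$. Then $u_1$ is not a shortest vector, which forces
  $\sX_1 \gg 1$. By \eqref{E:Siegel}, applied to the shortest vector, and
  Lemma~\ref{L:one}, these pairs $(\Lambda; \pm u_1)$ have measure $\ll B^{-\eta/4} \sX_1$.
  Each has $\ll \prod_{k \ge 2} \sX_k$ extensions, so they are negligible.

  For the other pairs, we have $\sX_k s^2 \ge B^{\eta/4}$ for all $k \ge 2$.
  The number of points of a coset of~$q\Lambda$ in an annular sector of outer
  radius~$R \gg s$ is the area divided by~$q^2$, with an error $O(R/s)$.
  We detect primitivity by M\"obius inversion over the common divisor, which is
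  $\ll \sqrt{\sX_k}/s$. It follows that the number of primitive~$\pm u_k$ with
  $\sX_k < X_k \le e^\eta \sX_k$, direction in~$I_k$ and a given class in~$\PP^1(\Z/q\Z)$ is
  \[ \frac{3}{\pi} (e^\eta - 1) \sX_k \frac{\nu_\infty(I_k)}{\#\PP^1(\Z/q\Z)}
       + O\Bigl(\frac{\sqrt{\sX_k}}{s} \log B\Bigr) \,. \]
  The error is $o(\sX_k)$. Tuples in which two vectors agree up to sign are negligible,
  since $\sX_k \ge B^{\eta/2}$. The group $\GL(2,\Z/q\Z)$ acts transitively
  on~$\PP^1(\Z/q\Z)$, so the number of permitted residues of $(u_2, \ldots, u_n)$ does not
  depend on the residue of~$u_1$. Integrating over $(\Lambda; \pm u_1)$ by means
  of~\eqref{E:Siegel} gives~\eqref{E:cube}.

  The product in~\eqref{E:cube} is $(3/\pi)^n$ times the integral of $e^{\sum t_i}$ over the
  cube. The cubes that meet the hyperplane $\sum_i t_i = \log B$ contribute
  $O(\eta B (\log B)^{n-1})$. Since
  \[ \int_{\mathcal{D}} e^{\sum t_i}\,dt = W_n \int_0^{\log B} y^{n-1} e^y \,dy \sim W_n B (\log B)^{n-1} \,, \]
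  the result follows on letting $B \to \infty$ and then $\eta \to 0$.
\end{proof}

Let $L$ be admissible, with an adelic metric, and let $f_v$ be as in~\eqref{E:HL}.
We define $w_v = (\lambda_v f_v)^{-a}$ on the balanced tuples in~$\PP^1(\Q_v)^n$ and
$w_v = 0$ on all other tuples, and we set
\[ \sigma_v = \int_{\PP^1(\Q_v)^n} w_v \,d\nu_v \,. \]
The function~$w_v$ is continuous almost everywhere. For $v = \infty$, this uses that the
set where $\dist(z(\theta), z_0) = r_0$ is a null set, as it meets each orbit
of~$\PGL(2,\R)$ in a null set. For almost all~$p$, we have $w_p = 1$ on tuples of distinct
points of which no three are congruent modulo~$p$.

\begin{lemma} \label{L:local}
  We have $0 < \sigma_v < \infty$ for all~$v$, and $\int |w_p - 1| \,d\nu_p \ll p^{-1-\delta}$.
\end{lemma}

\begin{proof}
  Positivity is clear. By Lemma~\ref{L:cluster}(c) and the proof of
  Proposition~\ref{P:balanced},
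  \[ w_v \ll \prod_{S \in \calS} m_{S,v}^{\gamma_n(j)} \,, \]
  uniformly in~$v$. A disk of radius~$\rho$ has measure $\ll \rho$. Choosing the points one
  after the other, as in the proof of Proposition~\ref{P:sharp}, we see that the tuples
  with $m_{S,v} \asymp M_S$ for all $S \in \calS$ have measure $\ll \prod_S M_S^{-(j-1)}$.
  By~\eqref{E:gamma}, $j - 1 - \gamma_n(j) > 1$. Summing over the~$M_S$, which run through
  the powers of~$p$ if $v = p$ and the powers of~$2$ if $v = \infty$, shows that $\sigma_v$
  is finite. The tuples with three congruent points modulo~$p$ have measure $\ll p^{-2}$.
  The integral of~$w_p$ over them is $\ll p^{-1-\delta}$, because on the balanced ones
  some $m_{S,p}$ with $S \in \calS$ is at least~$p$.
\end{proof}

We can now prove the main result.

\begin{theorem} \label{T:main}
  Let $n \ge 5$ and $a = 2/(n-3)$. Let $L$ be an admissible $\Q$-line bundle
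  on~$\Mb_{0,n}$ over~$\Q$, for instance $L = \kappa$, with any adelic metric.
  Then, as $B \to \infty$,
  \[ \#\{x \in M_{0,n}(\Q) : H_L(x) \le B\} \sim c_L\, B^a (\log B)^{n-1} \,, \]
  where
  \[ c_L = a^{n-1} \Bigl(\frac{3}{\pi}\Bigr)^n \frac{2}{(n-2)\,(n-2)!} \prod_v \sigma_v > 0 \,. \]
\end{theorem}

\begin{proof}
  Let $w = \prod_v w_v$. By \eqref{E:HL}, \eqref{E:Phi} and Proposition~\ref{P:balanced},
  \[ \#\{x \in M_{0,n}(\Q) : H_L(x)^a \le B\} = \mu\Bigl\{\prod_i X_i \le B\, w(\theta)\Bigr\} \,. \]
  For a large parameter~$R$, we compare $w$ with
  \[ w^R = \min\Bigl\{\sqrt{R},\ w_\infty \prod_{p \le R} w_p\Bigr\} \,, \]
  to which Proposition~\ref{P:equi} applies. If no three points are congruent modulo any
  prime $p > R$, then $w^R = \min\{\sqrt{R}, w\}$.

  Suppose that a configuration satisfies $\prod_i X_i \le B w^R$, but not
  $\prod_i X_i \le B w$. Then three of its points are congruent modulo some $p > R$.
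  We sum Corollary~\ref{C:box} over these primes and over dyadic ranges; this is a simple
  instance of Ekedahl's sieve~\cite{Eke}. For $B \ge R$, the measure of these
  configurations is
  \[ \ll \sqrt{R}\, B (\log B)^{n-1} \sum_{p > R} p^{-2} \ll R^{-1/2} B (\log B)^{n-1} \,. \]

  Suppose instead that it satisfies $\prod_i X_i \le B w$, but not $\prod_i X_i \le B w^R$.
  Then it is balanced and $\Phi(x) \ll B$. Either three of its points are congruent modulo
  some $p > R$, or $w > \sqrt{R}$. By \eqref{E:G} and~\eqref{E:gamma}, we have
  $G(x) \gg R$ in the first case and $G(x) \gg w > \sqrt{R}$ in the second.
  By Proposition~\ref{P:sharp}, these configurations have measure
  $\ll R^{-\delta} B (\log B)^{n-1}$.

  By Lemma~\ref{L:local}, the function $\prod_v \max\{1, w_v\}$ is integrable and the
  product $\prod_v \sigma_v$ converges absolutely. By the Borel--Cantelli lemma,
  $w^R \to w$ almost everywhere. So $\int w^R \,d\nu \to \prod_v \sigma_v$ by dominated
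  convergence. Letting $B \to \infty$ and then $R \to \infty$, we obtain
  \[ \#\{x \in M_{0,n}(\Q) : H_L(x)^a \le B\}
       \sim \Bigl(\frac{3}{\pi}\Bigr)^n W_n \prod_v \sigma_v \cdot B (\log B)^{n-1} \,. \]
  It remains to replace $B$ by~$B^a$.
\end{proof}

\section{The leading constant} \label{S:const}

We recall the constants in~\eqref{E:manin} for our situation. Let $\mathcal{C}$ be the dual
of the effective cone of~$M^\circ$, and let $dy$ be the Lebesgue measure for which the dual
lattice of~$\Pic M^\circ$ has covolume~$1$. Then
\[ \alpha = \frac{1}{(n-1)!} \int_{\mathcal{C}} e^{-\langle -K, y \rangle} \,dy \,. \]
On~$M^\circ$ we have $aL = -K$, so the metric on~$L$ defines a measure on
each~$M^\circ(\Q_v)$. If $\tau_v$ is its total mass, then
$\tau = \tau_\infty \prod_p (1 - 1/p)^n \tau_p$. The identification of $aL$ with~$-K$ is
unique up to a scalar, which does not affect~$\tau$.

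\begin{proposition} \label{P:const}
  We have
  \[ \alpha = \frac{W_n}{2^{n-1}} \qquad\text{and}\qquad
     \tau = \frac{\pi^n}{2\zeta(2)^n} \prod_v \sigma_v \,. \]
  Consequently $c_L = a^{n-1} \alpha \tau$, as predicted by~\eqref{E:manin}.
\end{proposition}

\begin{proof}
  Under~\eqref{E:Pic}, $-K = (2, \ldots, 2)$. The invariants of $n$ vectors
  under~$\operatorname{SL}(2)$ are generated by the~$[ik]$, so $\mathcal{C}$ is given by
  $y_i + y_k \ge 0$ for $i \ne k$. In the coordinates $t = 2y$, we have
  $\langle -K, y \rangle = \sum_i t_i$. The dual lattice consists of the integer vectors~$t$
  whose entries all have the same parity, so it has covolume~$2^{n-1}$.
  This gives the value of~$\alpha$.

  Equip the groups $\PGL(2,\Q_v)$ with the Haar measures that come from a gauge form
  over~$\Z$. Then $\PGL(2,\Z_p)$ has volume $1 - p^{-2}$. The Tamagawa number of~$\PGL(2)$
  is~$2$, so $\PGL(2,\R)/\PGL(2,\Z)$ has volume~$2\zeta(2)$. The measure on~$M^\circ(\Q_v)$
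  is the quotient by Haar measure of the invariant measure
  \[ (\lambda_v f_v)^{-a} \prod_i \frac{|u_i \wedge du_i|_v}{\|u_i\|_v^2} \]
  on~$U(\Q_v)$. Each factor of the last product is $\pi \nu_\infty$ if $v = \infty$, and
  $(1 + 1/p)\nu_p$ if $v = p$. As in the proof of Proposition~\ref{P:balanced}, the group
  elements that move a given tuple to a balanced one form a coset of~$\PGL(2,\Z_p)$
  if $v = p$, and a set of volume~$2\zeta(2)$ if $v = \infty$. Therefore
  \[ \tau_p = \frac{(1 + 1/p)^n}{1 - p^{-2}}\, \sigma_p \qquad\text{and}\qquad
     \tau_\infty = \frac{\pi^n}{2\zeta(2)}\, \sigma_\infty \,. \]
  This gives the value of~$\tau$. The last claim follows since $\pi/(2\zeta(2)) = 3/\pi$.
\end{proof}

\begin{example}
  Take the height~$H$ of the introduction. For $n = 5$ we find $\alpha = 1/144$ and
  $\tau_p = 1 + 5/p + 1/p^2$, in agreement with~\cite{B5}. For $n = 6$, the number of points
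  has order $B^{2/3} (\log B)^5$, with $\alpha = 1/1536$ and
  \[ p^3 \tau_p = p^3 + 6p^2 - 4p - 9 + 10 (p+1)^2 \frac{p-1}{p^{4/3} - 1} \,. \]
  The polynomial counts the $\mathbb{F}_p$-points of~$M^\circ$. The last term comes from the
  ten ways of splitting the six points into two triples. So triple collisions do contribute
  to the main term, and Proposition~\ref{P:sharp} says that this contribution converges.
\end{example}

\begin{remark}
  We have worked only over~$\Q$, and we have not treated all ample line bundles.
  Admissibility enters in two ways: $L$ agrees with~$\kappa$ on~$M^\circ$, which determines
  the main term, and $H_L \gg H$, which allows us to apply Proposition~\ref{P:sharp}.
  For a line bundle that gives substantially less weight to triple collisions, such as
  $K + 2\Delta$ for large~$n$, our upper bounds are not sufficient.
\end{remark}

\begin{thebibliography}{BDW}

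\bibitem[BM]{BM} V.~V. Batyrev and Yu.~I. Manin,
  \emph{Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques},
  Math. Ann. \textbf{286} (1990), 27--43.

\bibitem[BT]{BT} V.~V. Batyrev and Yu.~Tschinkel,
  \emph{Tamagawa numbers of polarized algebraic varieties},
  Ast\'erisque \textbf{251} (1998), 299--340.

\bibitem[BD]{BD} C.~Bernert and U.~Derenthal,
  \emph{Points of bounded height on quintic del Pezzo surfaces over number fields},
  arXiv:2405.20293.

\bibitem[BDW]{BDW} C.~Bernert, U.~Derenthal and F.~Wilsch,
  \emph{Equidistribution and the torsor method}, arXiv:2607.14866.

\bibitem[BY]{BY} M.~Bhargava and A.~Yang,
  \emph{On the number of integral binary $n$-ic forms having bounded Julia invariant},
  Bull. Lond. Math. Soc. \textbf{54} (2022).

\bibitem[Bra]{Bra} L.~Braun,
  \emph{The moduli space of stable rational curves with seven marked points is not a Mori Dream Space},
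  arXiv:2611.41144.

\bibitem[Br1]{B5} R.~de la Bret\`eche,
  \emph{Nombre de points de hauteur born\'ee sur les surfaces de del Pezzo de degr\'e~5},
  Duke Math. J. \textbf{113} (2002), 421--464.

\bibitem[Br2]{B6} R.~de la Bret\`eche,
  \emph{R\'epartition des points rationnels sur la cubique de Segre},
  Proc. Lond. Math. Soc. (3) \textbf{95} (2007), 69--155.

\bibitem[Bro]{Bro} T.~Browning,
  \emph{Revisiting the Manin--Peyre conjecture for the split del Pezzo surface of degree~5},
  New York J. Math. \textbf{28} (2022).

\bibitem[BMe]{BMe} A.~Bruno and M.~Mella,
  \emph{The automorphism group of $\Mb_{0,n}$},
  J. Eur. Math. Soc. \textbf{15} (2013), 949--968.

\bibitem[CT]{CT} A.-M. Castravet and J.~Tevelev,
  \emph{$\Mb_{0,n}$ is not a Mori dream space},
  Duke Math. J. \textbf{164} (2015), 1641--1667.

\bibitem[Eke]{Eke} T.~Ekedahl,
  \emph{An infinite version of the Chinese remainder theorem},
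  Comment. Math. Univ. St. Paul. \textbf{40} (1991), 53--59.

\bibitem[FMT]{FMT} J.~Franke, Yu.~I. Manin and Yu.~Tschinkel,
  \emph{Rational points of bounded height on Fano varieties},
  Invent. Math. \textbf{95} (1989), 421--435.

\bibitem[HB]{HB} D.~R. Heath-Brown,
  \emph{Diophantine approximation with square-free numbers},
  Math. Z. \textbf{187} (1984), 335--344.

\bibitem[HP]{HP} B.~Hollering and D.~Pavlov,
  \emph{Parke--Taylor varieties}, arXiv:2509.09323.

\bibitem[HS]{HS} B.~Hutz and M.~Stoll,
  \emph{Smallest representatives of $\operatorname{SL}(2,\Z)$-orbits of binary forms and endomorphisms of~$\PP^1$},
  Acta Arith. \textbf{189} (2019), 283--308.

\bibitem[KM]{KM} S.~Keel and J.~McKernan,
  \emph{Contractible extremal rays on $\Mb_{0,n}$},
  Handbook of Moduli, Vol.~II, International Press, 2013, 115--130.

\bibitem[KT]{KT} S.~Keel and J.~Tevelev,
  \emph{Equations for $\Mb_{0,n}$},
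  Internat. J. Math. \textbf{20} (2009), 1159--1184.

\bibitem[LT]{LT} B.~Lehmann and S.~Tanimoto,
  \emph{A counterexample to Manin's Conjecture for almost Fano varieties},
  arXiv:2611.08890.

\bibitem[Mul]{Mul} S.~Mullane,
  \emph{Isoresidual fibrations and the birational geometry of moduli of pointed stable curves},
  arXiv:2510.25044.

\bibitem[Pey]{Pey} E.~Peyre,
  \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano},
  Duke Math. J. \textbf{79} (1995), 101--218.

\bibitem[Rum]{Rum} R.~Rumely,
  \emph{The minimal resultant locus},
  Acta Arith. \textbf{169} (2015), 251--290.

\bibitem[Sie]{Sie} C.~L. Siegel,
  \emph{A mean value theorem in geometry of numbers},
  Ann. of Math. (2) \textbf{46} (1945), 340--347.

\bibitem[SC]{SC} M.~Stoll and J.~E. Cremona,
  \emph{On the reduction theory of binary forms},
  J. Reine Angew. Math. \textbf{565} (2003), 79--99.

\end{thebibliography}

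\end{document}
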